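\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath,amsthm,amssymb}
\usepackage[mathscr]{eucal}
\usepackage[bookmarks=false]{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\M}{\mathbb M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cU}{\mathcal U}
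\newcommand{\cV}{\mathcal V}
\newcommand{\sU}{\mathscr U}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Lattice factors with non-isomorphic ultrapowers]{Higher rank lattice factors with non-isomorphic ultrapowers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the II$_1$ factors $L(\PSL_m(\Z))$, $m\geq 3$, have pairwise non-isomorphic ultrapowers, for every choice of ultrafilters. Thus no two of them are elementarily equivalent. The main step is a lifting theorem. For $m\geq 4$, an isomorphism between an ultrapower of $L(\PSL_m(\Z))$ and an ultrapower of an arbitrary separable II$_1$ factor $N$ is given, on $L(\PSL_m(\Z))$, by genuine embeddings into amplifications of $N$.
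\end{abstract}

\maketitle

\section{Introduction}

An ultrapower forgets a great deal about a II$_1$ factor. By the Keisler--Shelah theorem, two II$_1$ factors have isomorphic ultrapowers, for some pair of ultrafilters, exactly when they are elementarily equivalent. Every elementary equivalence class contains uncountably many separable factors \cite{FHS14}. It is therefore a basic problem to decide which features of a factor can be read from its ultrapowers.

Boutonnet, Chifan and Ioana \cite{BCI17} found a continuum of elementary equivalence classes by studying iterated central sequences in McDuff's factors. Factors without property Gamma call for other methods. Chifan, Ioana and Kunnawalkam Elayavalli \cite{CIKE23} constructed such a factor which is not elementarily equivalent to $L(\mathbb F_2)$. Peterson \cite{Pe26} obtained a continuum of classes from free products, and separated the free group factors from all property (T) factors. Most recently, Ando and Goldbring \cite{AG26} and Alekseev and Thom \cite{AT26} distinguished a continuum of matrix ultraproducts.

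These results do not compare the classical property (T) factors $L(\PSL_m(\Z))$ with each other. Even the isomorphism problem for these factors, a special case of Connes' rigidity conjecture, was settled only very recently \cite{OA26a,OA26b}. The theorems of \cite{OA26a,OA26b} concern bimodules of finite index. An isomorphism of ultrapowers provides, on the face of it, only an approximate embedding of one factor into the other. This alone carries no information: since $\PSL_m(\Z)$ is residually finite, its factor embeds approximately into every II$_1$ factor.

In this paper we show that the approximate embeddings which come from an isomorphism of ultrapowers can be corrected to true embeddings. We deduce that every ultrapower of $L(\PSL_m(\Z))$ determines $m$.

\subsection{Statement of the results}

We write $\Gamma_m=\PSL_m(\Z)$, and we denote by $N^t$ the amplification of a II$_1$ factor $N$ by $t>0$.

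\begin{theorem}\label{main}
Let $m>n\geq 3$ be integers and let $t>0$.

Then $L(\Gamma_m)^{\cU}$ and $(L(\Gamma_n)^t)^{\cV}$ are non-isomorphic, for all ultrafilters $\cU$ and $\cV$.
\end{theorem}

Theorem \ref{main} rests on the following lifting theorem, in which the factors on the other side are arbitrary.

\begin{theorem}\label{lifting}
Let $m\geq 4$, let $(N_j)_j$ be a family of separable II$_1$ factors, and let
$\theta:L(\Gamma_m)^{\cU}\rightarrow\prod_{\cV}N_j$
be an isomorphism. For $\gamma\in\Gamma_m$, write $\theta(u_\gamma)=(v_{\gamma,j})_j$ with $v_{\gamma,j}\in\sU(N_j)$. Let $F\subset\Gamma_m$ be finite and let $\eps>0$.

Then for $\cV$-almost every $j$ there are a projection $p\in\M_2(N_j)$ and a unital normal embedding $\pi:L(\Gamma_m)\rightarrow p\M_2(N_j)p$, with trivial relative commutant, such that
\[\|\pi(u_\gamma)-v_{\gamma,j}\oplus 0\|_2<\eps,\quad\text{for all }\gamma\in F.\]
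In particular, if a separable II$_1$ factor $N$ is elementarily equivalent to $L(\Gamma_m)$, then $L(\Gamma_m)$ is an irreducible subfactor of $N^t$, for values of $t$ arbitrarily close to $1$.
\end{theorem}

By the result of \cite{FHS14} recalled above, one cannot conclude that $N\cong L(\Gamma_m)$. We do not know whether Theorem \ref{lifting} holds for $m=3$. That case is not needed for Theorem \ref{main}.

\begin{corollary}\label{maincor}
Let $m\geq 4$ and let $\Lambda$ be any countable group such that $L(\Lambda)^{\cV}\cong L(\Gamma_m)^{\cU}$, for some ultrafilters $\cU$ and $\cV$.

Then $\Lambda$ is not isomorphic to a discrete subgroup of $\GL_n(\R)$ with $n<m$, and $\Lambda$ does not have the approximation property of Haagerup and Kraus. In particular, $\Lambda$ is not hyperbolic.
\end{corollary}

The proofs consist of three steps.
\begin{itemize}
\item In Section \ref{sectiongroup} we show that the distance to the group $\Gamma_m$ inside $L(\Gamma_m)$ is given by a first order formula. An isomorphism of ultrapowers then produces maps $\Gamma_m\rightarrow\sU(N_j)$ which are almost multiplicative {\it uniformly on the whole group}. The formula combines bounded generation \cite{CK83} with a form of the linearity test of \cite{BLR93}. A test of the same kind defines groups inside matrix ultraproducts in \cite{AG26}, and uniform stability of abelian groups is applied to those ultraproducts in \cite{AT26}. For the first order rigidity of the lattices themselves, see \cite{ALM19}.
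\item In Section \ref{sectionstability} we prove that such a map, if it is almost irreducible, is close to a representation. We induce to $\SL_m(\R)$, correct the map on the triangular subgroup by the dilation method of De Chiffre, Ozawa and Thom \cite{DOT19}, and extend the result through the parabolic subgroups. This scheme is modelled on the vanishing theorem of Burger and Monod \cite{BM02}, which was adapted to uniform stability in \cite{GLMR23}; see also \cite{BOT13}. The stability theorems for lattices in \cite{BOT13,GLMR23} concern submultiplicative norms on matrices and do not cover the norm $\|\cdot\|_2$.
\item In Section \ref{sectionrank} we prove the obstruction to embeddings that Theorem \ref{main} requires. We cannot quote \cite{OA26a,OA26b} here, since our embeddings are not known to have finite index. The argument develops ideas of Skandalis \cite{Sk88}, Ozawa \cite{Oz04}, Ozawa and Popa \cite{OP04}, and Boutonnet, Ioana and Peterson \cite{BIP21}. As in Zimmer's work on orbit equivalence \cite{Zi84}, induction gives access to the diagonal subgroup of $\SL_m(\R)$.
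\end{itemize}

\section{Preliminaries}

\subsection{Terminology}
A tracial von Neumann algebra $N$ comes with a faithful normal tracial state $\tau$ and the associated norm $\|\cdot\|_2$. Distances refer to this norm, while a {\it contraction} is an element of operator norm at most $1$. We write $\sU(N)$ for the unitary group. In Theorems \ref{lifting} and \ref{stability}, the algebra $\M_2(N)$ carries the trace $\Tr\otimes\tau$. The canonical unitaries of a group von Neumann algebra $L(\Gamma)$ are denoted by $u_\gamma$, and we regard $\Gamma$ as a subset of $\sU(L(\Gamma))$. The elementary matrix with entry $t$ in position $(i,j)$ is $e_{ij}(t)$.

Ultrafilters live on arbitrary sets, and ultraproducts are tracial. A statement holds for {\it $\cV$-almost every $j$} if the set of such $j$ belongs to $\cV$. Recall that every unitary in an ultraproduct is represented by a family of unitaries. An ultraproduct of II$_1$ factors is a II$_1$ factor, so isomorphisms between such ultraproducts preserve the trace.

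\subsection{The cocycle of a lattice}\label{sectioncocycle}
Let $\Gamma$ be a lattice in $G=\SL_m(\R)$, and let $\mu$ be the invariant probability measure on $X=G/\Gamma$. Fix a Borel section $X\ni x\mapsto\hat x\in G$, and define $c:G\times X\rightarrow\Gamma$ by
\[g\hat x=\widehat{gx}\,c(g,x).\]
Then $c(gh,x)=c(g,hx)c(h,x)$.

\begin{lemma}\label{cocycle}
The cocycle $c$ has the following properties.
\begin{enumerate}
\item We have $\mu(\{x\,|\,c(g,x)\neq e\})\rightarrow 0$ as $g\rightarrow e$.
\item For every compact $\Omega\subset G$ and $\eps>0$, there is a finite set $F\subset\Gamma$ such that $\mu(\{x\,|\,c(g,x)\notin F\})<\eps$, for all $g\in\Omega$.
\item Let $f_i:\Gamma\times X\times X\rightarrow[0,4]$ be a sequence of Borel functions such that $\int f_i(c(g,x),gx,x)\,d\mu(x)\rightarrow 0$, for all $g\in G$. Then $\iint f_i(\gamma,x',x)\,d\mu(x')\,d\mu(x)\rightarrow 0$, for all $\gamma\in\Gamma$.
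\end{enumerate}
\end{lemma}

{\it Proof.} Let $D=\{\hat x\,|\,x\in X\}$ and normalize the Haar measure so that $|D|=1$. Then $\mu(\{x\,|\,c(g,x)=\gamma\})=|gD\cap D\gamma|$. So (1) and (2) follow from the continuity of $g\mapsto 1_{gD}\in L^1(G)$.

For fixed $x$, the map $g\mapsto(c(g,x),gx)$ is a Borel bijection from $G$ onto $\Gamma\times X$, which carries the Haar measure to the product of the counting measure and $\mu$. Let $\nu$ be a probability measure equivalent to the Haar measure. The image of $\nu\times\mu$ under $(g,x)\mapsto(c(g,x),gx,x)$ is then equivalent to $\mu\times\mu$ on each set $\{\gamma\}\times X\times X$. The functions $f_i$ tend to $0$ in measure for this image, and (3) follows.
\hfill$\blacksquare$

\section{Recovering the group from an ultrapower}\label{sectiongroup}

In this section $m\geq 4$ and $M=L(\Gamma_m)$.

\subsection{A formula for the distance to the group}
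Let $\Delta=\{e_{1m}(t)\,|\,t\in\Z\}<\Gamma_m$. Let $a$ be a signed permutation matrix with $ae_{1m}(t)a^{-1}=e_{2m}(t)$, and put $b=e_{21}(1)$, so that $be_{1m}(t)b^{-1}=e_{1m}(t)e_{2m}(t)$.

\begin{lemma}\label{root}
There are a finite set $S_0\subset\Gamma_m$ and $C>0$ such that the function
\[f(y)=C\Big(\|y\,u_ayu_a^*-u_byu_b^*\|_2+\sum_{\gamma\in S_0}\|[y,u_\gamma]\|_2\Big)\]
vanishes on $\Delta$ and satisfies $\dist(y,\Delta)\leq f(y)$, for all $y\in\sU(M)$.
\end{lemma}

{\it Proof.} Consider the copies of $\SL_2(\Z)$ in $\SL_m(\Z)$ which act on two coordinates $i,j$ with $1<i<j<m$, together with their conjugates by $e_{1l}(1)$ and by $e_{lm}(1)$, for $1<l<m$. This is a finite family of subgroups, all of which centralize $e_{1m}(1)$. Since $m\geq 4$, the group they generate contains $e_{1j}(1)=[e_{1i}(1),e_{ij}(1)]$ and $e_{jm}(1)=[e_{ji}(1),e_{im}(1)]$, for every $1<j<m$. A matrix commuting with all of these is a scalar matrix apart from its $(1,m)$ entry. Hence, if $C_\Sigma<\Gamma_m$ denotes the image of the centralizer of $\Sigma$, the intersection of the groups $C_\Sigma$ over our family is $\Delta$.

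Let $\Sigma$ belong to the family, and let it act on $\Gamma_m$ by conjugation. Suppose that $\gamma$ has a non-amenable stabilizer. A subgroup of index at most $2$ of the stabilizer commutes with a lift of $\gamma$ to $\SL_m(\Z)$. Since non-amenable subgroups of $\SL_2(\Z)$ are Zariski dense in $\SL_2$, we get $\gamma\in C_\Sigma$. Thus the non-amenable group $\Sigma$ acts on $\Gamma_m\setminus C_\Sigma$ with amenable stabilizers, and $\ell^2(\Gamma_m\setminus C_\Sigma)$ has no almost invariant vectors. Summing over the family, we obtain $C_0>0$ and a finite set $S_0$ centralizing $\Delta$ such that
\begin{equation}\label{gap}
\|y-E_{L(\Delta)}(y)\|_2\leq C_0\sum_{\gamma\in S_0}\|[y,u_\gamma]\|_2,\quad\text{for all }y\in M.
\end{equation}

Let $y\in\sU(M)$. The polar decomposition of $E_{L(\Delta)}(y)$ gives $z\in\sU(L(\Delta))$ with $\|y-z\|_2\leq 2\|y-E_{L(\Delta)}(y)\|_2$. Write $z=\sum_tz_tu_{e_{1m}(t)}$. Since $\sum_t|z_t|^2=1$, we have
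\[\|z\,u_azu_a^*-u_bzu_b^*\|_2^2=2-2\sum_t|z_t|^2\,\mathrm{Re}\,z_t\geq\inf_t\,(2-2\,\mathrm{Re}\,z_t)=\dist(z,\Delta)^2.\]
Therefore $\dist(y,\Delta)\leq\|y\,u_ayu_a^*-u_byu_b^*\|_2+4\|y-z\|_2$. By \eqref{gap}, the required inequality holds with $C=1+8C_0$. It is clear that $f$ vanishes on $\Delta$.
\hfill$\blacksquare$

By a theorem of Carter and Keller \cite{CK83}, every element of $\SL_m(\Z)$ is a product of a bounded number of elementary matrices. So there are $\gamma_1,\dots,\gamma_\ell\in\Gamma_m$ with $\Gamma_m=(\gamma_1\Delta\gamma_1^{-1})\cdots(\gamma_\ell\Delta\gamma_\ell^{-1})$. Lemma \ref{root} and the triangle inequality give, for every $y\in\sU(M)$,
\begin{equation}\label{formula}
\dist(y,\Gamma_m)=\inf_{z_1,\dots,z_\ell\in\sU(M)}\Big(\Big\|y-\prod_{i=1}^\ell u_{\gamma_i}z_iu_{\gamma_i}^*\Big\|_2+\sum_{i=1}^\ell f(z_i)\Big).
\end{equation}

\subsection{Uniform approximate representations}
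Since $\Gamma_m$ is icc and has property (T), there are a finite set $S\subset\Gamma_m$ and $\kappa>0$ such that
\begin{equation}\label{full}
\|y-\tau(y)\|_2\leq\kappa\sum_{\gamma\in S}\|[y,u_\gamma]\|_2,\quad\text{for all }y\in M.
\end{equation}

\begin{definition}\label{approx}
Let $\Gamma$ be a group, $S\subset\Gamma$ a finite set, and $\kappa,\delta>0$. Let $N$ be a II$_1$ factor. A map $\varphi:\Gamma\rightarrow\sU(N)$ is an {\it $(S,\kappa,\delta)$-representation} if
\begin{enumerate}
\item[(i)] $\|\varphi(\gamma)\varphi(\gamma')-\varphi(\gamma\gamma')\|_2\leq\delta$, for all $\gamma,\gamma'\in\Gamma$, and
\item[(ii)] $\|y-\tau(y)\|_2\leq\kappa\sum_{\gamma\in S}\|[y,\varphi(\gamma)]\|_2+\delta$, for every contraction $y\in N$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{uniform}
In the setting of Theorem \ref{lifting}, let $S$ and $\kappa$ be as in \eqref{full}, and let $\delta>0$.

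Then for $\cV$-almost every $j$ there is an $(S,\kappa,\delta)$-representation $\varphi:\Gamma_m\rightarrow\sU(N_j)$ such that $\varphi(\gamma)=v_{\gamma,j}$, for all $\gamma\in F$.
\end{proposition}

{\it Proof.} The group $\Gamma_m$ is finitely presented. After enlarging $F$, we may assume that $F$ contains $S\cup\{e\}$, and that $\Gamma_m$ is presented by the generating set $F$ and those relations $\gamma\gamma'=\gamma''$ which hold between elements of $F$. Put $\eta=\min(\delta,1)/100$.

For a II$_1$ factor $N$, a family $v=(v_\gamma)_\gamma$ in $\sU(N)$, and $y\in\sU(N)$, let $d(y;v)$ be the right side of \eqref{formula}, with $M$ replaced by $N$ and every $u_\gamma$ replaced by $v_\gamma$, also inside $f$. Since unitaries lift to unitaries, the value of $d$ in an ultraproduct is the limit of its values in the coordinates. By \eqref{formula}, the function $d(\,\cdot\,;(u_\gamma)_\gamma)$ on $\sU(M^{\cU})$ is the distance to the group of unitaries represented by families of elements of $\Gamma_m$. Let $\cG$ be the image of this group under $\theta$. Distinct elements of $\cG$ are at distance $\sqrt2$, and
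\[\dist((y_j)_j,\cG)=\lim_{\cV}d(y_j;(v_{\gamma,j})_\gamma),\quad\text{for all }y_j\in\sU(N_j).\]

Let $D_j=\{y\in\sU(N_j)\,|\,d(y;(v_{\gamma,j})_\gamma)\leq\eta\}$. A family with $y_j\in D_j$ for $\cV$-almost every $j$ defines a unitary within $\eta$ of $\cG$. Conversely, a family of unitaries representing an element of $\cG$ lies in $D_j$ for $\cV$-almost every $j$. It follows that, for $\cV$-almost every $j$:
\begin{enumerate}
\item if $y,y'\in D_j$, then $yy'$ and $y^*$ are each within $3\eta$ of an element of $D_j$;
\item if $y,y'\in D_j$, then either $\|y-y'\|_2\leq 3\eta$ or $\|y-y'\|_2\geq 1$;
\item $1\in D_j$, $v_{\gamma,j}\in D_j$ for $\gamma\in F$, and $\|v_{\gamma,j}v_{\gamma',j}-v_{\gamma\gamma',j}\|_2\leq\eta$ for $\gamma,\gamma'\in F$;
\item $\|y-\tau(y)\|_2\leq\kappa\sum_{\gamma\in S}\|[y,v_{\gamma,j}]\|_2+\delta$, for every contraction $y\in N_j$.
\end{enumerate}
Indeed, (3) is clear. If (1), (2) or (4) failed for $\cV$-almost every $j$, a choice of counterexamples would contradict the above properties of $\cG$, or the inequality \eqref{full}, which persists in $M^{\cU}$.

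Fix such a $j$. By (2), being at distance less than $1$ is an equivalence relation on $D_j$, with classes of diameter at most $3\eta$. Define the product of the classes of $y$ and $y'$ to be the class of any element within $3\eta$ of $yy'$. Since $12\eta<1$, this product is well defined and associative, and by (1) and (3) the classes form a group. By (3), there is a homomorphism from $\Gamma_m$ to this group which sends each $\gamma\in F$ to the class of $v_{\gamma,j}$. Let $\varphi(\gamma)$ be a representative of the image of $\gamma$, equal to $v_{\gamma,j}$ when $\gamma\in F$. Then $\|\varphi(\gamma)\varphi(\gamma')-\varphi(\gamma\gamma')\|_2\leq 6\eta$ for all $\gamma,\gamma'\in\Gamma_m$. Together with (4), this finishes the proof.
\hfill$\blacksquare$

\section{Stability of approximate representations}\label{sectionstability}

This section is devoted to the following result.

\begin{theorem}\label{stability}
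Let $\Gamma$ be a lattice in $G=\SL_m(\R)$, where $m\geq 3$. Let $S,F\subset\Gamma$ be finite sets and $\kappa,\eps>0$.

Then there is $\delta>0$ with the following property. For every separable II$_1$ factor $N$ and every $(S,\kappa,\delta)$-representation $\varphi:\Gamma\rightarrow\sU(N)$, there are a non-zero projection $p\in\M_2(N)$ and a homomorphism $\pi:\Gamma\rightarrow\sU(p\M_2(N)p)$ such that $\pi(\Gamma)'\cap p\M_2(N)p=\C p$ and $\|\pi(\gamma)-\varphi(\gamma)\oplus 0\|_2<\eps$, for all $\gamma\in F$.
\end{theorem}

It suffices to consider a sequence of triples $(N,\varphi,\delta)$ with $\delta\rightarrow 0$, and to construct $\pi$, for all but finitely many terms, so that $\|\pi(\gamma)-\varphi(\gamma)\oplus 0\|_2\rightarrow 0$ for each $\gamma\in\Gamma$. We fix such a sequence, omit its index, and discard finitely many terms whenever convenient. We write $T\approx T'$ if $\|T-T'\|_2\rightarrow 0$ along the sequence. {\it When $T$ and $T'$ depend on elements of $G$, this convergence is required to be uniform in these elements.} Note that $\|\varphi(e)-1\|_2\leq\delta$.

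\subsection{Induction}
Keep the notation of Section \ref{sectioncocycle}. Let $\cN=L^\infty(X)\bar\otimes N$, and let $G$ act on $\cN$ by $\sigma_g(y)(x)=y(g^{-1}x)$. By a {\it module} we mean a separable Hilbert space with a normal right action of $\cN$. A bounded operator $T$ between modules has {\it degree} $g\in G$ if $T(\xi y)=T(\xi)\sigma_g(y)$, for all vectors $\xi$ and all $y\in\cN$. The operators of degree $e$ on a module form a von Neumann algebra with a canonical semifinite trace $\Tr$. For the module $L^2(\cN)$, this is $(\cN,\tau)$ acting on the left.

If $T$ has degree $g$, we put $\|T\|_2=\Tr(T^*T)^{1/2}$. After embedding the modules into $\ell^2\otimes L^2(\cN)$, we can write $T=T_0(1\otimes\sigma_g)$ with $T_0\in\mathbb B(\ell^2)\bar\otimes\cN$. Since $\sigma_g$ preserves the trace, $\|T\|_2=\|T_0\|_2=\|T^*\|_2$. In particular, multiplication on either side by a contraction of any degree does not increase $\|\cdot\|_2$.

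Define a unitary $W_g$ of degree $g$ on $L^2(\cN)=L^2(X;L^2(N))$ by
\[(W_g\xi)(gx)=\varphi(c(g,x))\xi(x).\]
Definition \ref{approx}(i) gives $\|W_gW_h-W_{gh}\|_2\leq\delta$, for all $g,h\in G$.

Let $B<G$ be the group of upper triangular matrices with positive diagonal, and let $A<B$ be the diagonal subgroup. Let $\cD$ be the set of conjugates in $B$ of the elements of $A\setminus\{e\}$. The next lemma is an approximate form of the Mautner phenomenon.

\begin{lemma}\label{mautner}
Let $a\in\cD$ and let $y\in\cN$ be a contraction, both of which may vary along the sequence. Assume that $W_{a^k}y\approx yW_{a^k}$, uniformly in $k\in\Z$.

Then $y\approx\tau(y)$.
\end{lemma}

{\it Proof.} Put $\ell(g)=\|W_gy-yW_g\|_2$, so that
\[\ell(g)^2=\int\|\varphi(c(g,x))y(x)-y(gx)\varphi(c(g,x))\|_2^2\,d\mu(x).\]
We have $\ell(gh)\leq\ell(g)+\ell(h)+2\delta$. By Lemma \ref{cocycle}(1), for each fixed term of the sequence, $\ell(g)\rightarrow\ell(e)\leq 2\delta$ as $g\rightarrow e$. Call $h\in G$ {\it contracted} if $a^{-k}ha^k\rightarrow e$ as $k\rightarrow+\infty$ or as $k\rightarrow-\infty$. Writing $h=a^k(a^{-k}ha^k)a^{-k}$, we get
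\[\ell(h)\leq 2\sup_k\ell(a^k)+6\delta,\quad\text{for every contracted }h.\]

Every element of $G$ is a product of contracted elements, whose number is bounded in terms of $m$ only. To see this we may assume that $a=\diag(a_1,\dots,a_m)$. Then $e_{ij}(t)$ is contracted if $a_i\neq a_j$. Otherwise it is the commutator of $e_{il}(t)$ and $e_{lj}(1)$, where $a_l\neq a_i$. Gaussian elimination now gives the assertion. Hence $\sup_g\ell(g)\rightarrow 0$.

By Lemma \ref{cocycle}(3), $\iint\|\varphi(\gamma)y(x)-y(x')\varphi(\gamma)\|_2^2\,d\mu(x')\,d\mu(x)\rightarrow 0$, for each $\gamma\in\Gamma$. Let $y_0=\int y(x)\,d\mu(x)\in N$. Taking $\gamma=e$ shows that $y\approx y_0$. Taking $\gamma\in S$ and using Definition \ref{approx}(ii) shows that $y_0\approx\tau(y)$.
\hfill$\blacksquare$

\subsection{The triangular subgroup}

\begin{lemma}\label{borel}
There are a module $\cE$, a continuous unitary representation $\rho$ of $B$ on $\cE$ with $\rho_b$ of degree $b$, and a contraction $J:L^2(\cN)\rightarrow\cE$ of degree $e$, such that
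\begin{enumerate}
\item $J^*J\approx 1$, $JJ^*\approx 1$, and $\rho_bJ\approx JW_b$ for $b\in B$;
\item for every $a\in\cD$, the only operators of degree $e$ on $\cE$ which commute with $\rho_a$ are the scalars.
\end{enumerate}
\end{lemma}

{\it Proof.} We first arrange (1). Since $B$ is solvable, it has a right invariant mean $\mathbb E$ as a discrete group. Define a contraction of degree $b$ by the weak integral
\[\Phi(b)=\mathbb E_h(W_h^*W_{hb}).\]
Then $\|\Phi(b)-W_b\|_2\leq\delta$ and $\Phi(e)=1$. Since $\Phi(b'^{-1}b)=\mathbb E_h(W_{hb'}^*W_{hb})$, the function $\Phi$ is positive definite. We also have
\[(W_h^*W_{hb}\xi)(bx)=\varphi(c(h,bx))^*\,\varphi(c(h,bx)c(b,x))\,\xi(x).\]
The right side has the same norm as $\xi(x)$, and equals $\xi(x)$ whenever $c(b,x)=e$. By Lemma \ref{cocycle}(1), $W_h^*W_{hb}\xi\rightarrow\xi$ as $b\rightarrow e$, uniformly in $h$. So $\Phi$ is strongly continuous at $e$.

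Let $\Phi(b)=V^*\rho_bV$ be the minimal Naimark dilation. Thus $\rho$ is a continuous unitary representation of $B$ on a separable Hilbert space, $V$ is an isometry, and the vectors $\rho_bV\xi$ are total. Because $\Phi(b)$ has degree $b$, the formula $(\rho_bV\xi)y=\rho_bV(\xi\sigma_b^{-1}(y))$ makes this space a module, for which $V$ has degree $e$ and $\rho_b$ has degree $b$. Moreover,
\[\|\rho_bV-VW_b\|_2^2=2-2\,\mathrm{Re}\,\tau(W_b^*\Phi(b))\leq 2\delta.\]
Hence $\rho_bVV^*\rho_b^*\approx VV^*$. Let $T$ be the element of least $\|\cdot\|_2$-norm in the closed convex hull of these projections. Then $0\leq T\leq 1$, $T$ commutes with $\rho(B)$, and $T\approx VV^*$. The projection $q=1_{[1/2,1]}(T)$ satisfies $\|q-T\|_2\leq 2\|T-T^2\|_2$, so $q\approx VV^*$. Let $\cE$ be the range of $q$ and put $J=qV$. Then (1) holds, and $\Tr(1_{\cE})\rightarrow 1$.

We now cut down $\cE$ in order to get (2). For $a\in\cD$, let $\cC_a$ be the algebra of operators of degree $e$ on $\cE$ which commute with $\rho_a$. If $T\in\cC_a$ is a contraction, then Lemma \ref{mautner} applies to $y=J^*TJ$, and so $T\approx JyJ^*\approx\tau(y)$. Since $a$ and $T$ may be chosen freely along the sequence, this holds uniformly in $a$ and $T$. Thus the traces of the projections of $\cC_a$ are uniformly close to $\{0,1\}$. We may assume that none of them lies in $[1/4,3/4]$, and that $\Tr(1_{\cE})<5/4$.

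By Zorn's lemma, there is a projection $p_a\in\cC_a$ which is minimal among those of trace at least $3/4$. If $p_a$ were a sum of two non-zero projections of $\cC_a$, one of them would have trace at least $3/8$, hence more than $3/4$. So $p_a\cC_ap_a=\C p_a$. Any projection of $\cC_a$ of trace at least $3/4$ has non-zero meet with $p_a$, and therefore dominates $p_a$. In particular $p_a$ is unique, and
\begin{equation}\label{equivariance}
\rho_bp_a\rho_b^*=p_{bab^{-1}},\quad\text{for all }a\in\cD\text{ and }b\in B.
\end{equation}

If $a,a'\in A\setminus\{e\}$, then $p_a\in\cC_{a'}$ by \eqref{equivariance}, so $p_a\geq p_{a'}$. Thus these projections are all equal to one projection $p$. Since $m\geq 3$, every elementary matrix in $B$ commutes with some $a\in A\setminus\{e\}$. These matrices and $A$ generate $B$. By \eqref{equivariance}, $p$ commutes with $\rho(B)$, and $p_a=p$ for all $a\in\cD$. As $p\approx 1$, replacing $\cE$ by $p\cE$ and $J$ by $pJ$ gives both (1) and (2).
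\hfill$\blacksquare$

\subsection{Extension to the whole group}

\begin{lemma}\label{extension}
Let $\cE,\rho,J$ be as in Lemma \ref{borel}.

Then there is a continuous unitary representation $v$ of $G$ on $\cE$ such that $v_g$ has degree $g$, $v_gJ\approx JW_g$ for $g\in G$, and $v_b\in\T\rho_b$ for $b\in B$.
\end{lemma}

{\it Proof.} For $g\in G$, put $B_g=B\cap g^{-1}Bg$. By the Bruhat decomposition, $g=brb'$ with $b,b'\in B$ and $r$ a signed permutation matrix. Then $B_g$ contains $b'^{-1}Ab'$, and $g$ conjugates this group onto $bAb^{-1}$. In particular, both $B_g$ and $gB_gg^{-1}$ meet $\cD$.

Put $U_g=JW_gJ^*$. By Lemma \ref{borel}(1), we have $U_gU_h\approx U_{gh}$, $U_g^*U_g\approx 1$, and $\rho_{gbg^{-1}}U_g\rho_b^*\approx U_g$ for $b\in B_g$. Let $T$ be the element of least $\|\cdot\|_2$-norm in the closed convex hull of $\{\rho_{gbg^{-1}}U_g\rho_b^*\,|\,b\in B_g\}$. Then $T\approx U_g$ and $T\rho_b=\rho_{gbg^{-1}}T$ for $b\in B_g$. By Lemma \ref{borel}(2), $T^*T$ and $TT^*$ are scalars. Dividing $T$ by its operator norm, we obtain a unitary $v_g\approx U_g$ of degree $g$ such that
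\begin{equation}\label{intertwine}
v_g\rho_bv_g^*=\rho_{gbg^{-1}},\quad\text{for all }b\in B_g.
\end{equation}
Lemma \ref{borel}(2) also shows that $v_b\in\T\rho_b$ for $b\in B$.

We claim that $v$ is a projective representation. For $1\leq i<m$, let $S_i<G$ be the copy of $\SL_2(\R)$ acting on the coordinates $i,i+1$. Let $R_i<B$ consist of the matrices whose $2\times2$ diagonal block at these coordinates is scalar. The group $R_i$ is normalized by $B$ and by $S_i$. Since $m\geq 3$, we have $R_i\cap A\neq\{e\}$.

Let $s\in S_i$ and $g\in G$. By the first paragraph, there is $a\in\cD\cap B_g$ with $gag^{-1}\in R_i$. Then $gag^{-1}\in B_s$ and $a\in B_{sg}$. By \eqref{intertwine}, the operator $v_{sg}^*v_sv_g$ commutes with $\rho_a$. It has degree $e$, so it is a scalar. The groups $S_i$ generate $G$, and the claim follows.

For $r$ antidiagonal, the set $BrB$ is open, and its elements can be written as $g=brb'$ with $b,b'$ depending continuously on $g$. As $v_g\in\T\rho_bv_r\rho_{b'}$, the homomorphism $v:G\rightarrow\sU(\cE)/\T$ is continuous on this open set, hence everywhere. By Bargmann's theorem \cite{Ba54}, it lifts to a continuous unitary representation $\tilde v$ of the universal cover $\widetilde G$, which is a double cover of $G$.

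For $\tilde g\in\widetilde G$ above $g$, write $\tilde v_{\tilde g}=\chi(\tilde g)v_g$ with $\chi(\tilde g)\in\T$. Since $v_gv_h\approx v_{gh}$, we have $\chi(\tilde g\tilde h)-\chi(\tilde g)\chi(\tilde h)\rightarrow 0$ uniformly. Every element of $\widetilde G$ is a product of boundedly many commutators, because this is true in $G$ and $\widetilde G$ is perfect. Therefore $\chi\rightarrow 1$ uniformly. The non-trivial element of the kernel of $\widetilde G\rightarrow G$ acts by a scalar $\pm1$ which is close to $1$, so it acts trivially. Thus $\tilde v$ is a representation of $G$ with the required properties.
\hfill$\blacksquare$

\medskip
{\bf Proof of Theorem \ref{stability}.} The representation $v$ of Lemma \ref{extension} and the action of $L^\infty(X)\subset\cN$ on $\cE$ form a system of imprimitivity over $G/\Gamma$. By Mackey's theorem \cite[Chapter 6]{Fo95}, there is a unitary representation $\pi$ of $\Gamma$ on a Hilbert space $\cE_0$ such that
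\[\cE=L^2(X;\cE_0),\qquad(v_g\xi)(gx)=\pi(c(g,x))\xi(x),\]
and the commutant of the system is $1\otimes\pi(\Gamma)'$. This commutant contains the right action of $N$. So $\cE_0$ is a right $N$-module, and $\pi$ acts by $N$-linear unitaries. By Lemma \ref{borel}(2), every $N$-linear operator on $\cE_0$ which commutes with $\pi(\Gamma)$ is a scalar.

The operator $J$ is given by a Borel field of $N$-linear contractions $J(x):L^2(N)\rightarrow\cE_0$. From $v_gJ\approx JW_g$ and Lemma \ref{cocycle}(3), we get
\[\iint\|\pi(\gamma)J(x)-J(x')\varphi(\gamma)\|_2^2\,d\mu(x')\,d\mu(x)\rightarrow 0,\quad\text{for each }\gamma\in\Gamma.\]
Let $J_0=\int J(x)\,d\mu(x)$. The case $\gamma=e$ gives $J\approx 1\otimes J_0$, so that $J_0^*J_0\approx 1$ and $J_0J_0^*\approx 1$. The general case gives $\|\pi(\gamma)J_0-J_0\varphi(\gamma)\|_2\rightarrow 0$.

Let $J_1$ be the partial isometry in the polar decomposition of $J_0$. Then $J_1\approx J_0$, and the $N$-dimension of $\ker J_1^*$ tends to $0$. Embedding this kernel into a second copy of $L^2(N)$, we extend $J_1^*$ to an $N$-linear isometry $\Theta:\cE_0\rightarrow L^2(N)\oplus L^2(N)$. The projection $p=\Theta\Theta^*$ and the homomorphism $\gamma\mapsto\Theta\pi(\gamma)\Theta^*$ satisfy the conclusion.
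\hfill$\blacksquare$

\section{Distinguishing the ultrapowers}\label{sectionrank}

\subsection{An obstruction to embeddings and proof of the main results}
The remaining ingredient is the following.

\begin{proposition}\label{rank}
Let $\Gamma$ be a lattice in $\SL_m(\R)$ and let $\Lambda$ be a discrete subgroup of $\GL_n(\R)$. Assume that there is a non-zero normal $*$-homomorphism $\pi:L(\Gamma)\rightarrow\M_r(L(\Lambda))$, for some $r\geq 1$.

Then $m\leq n$.
\end{proposition}

Before proving it, we derive the results stated in the introduction.

\medskip
{\bf Proof of Theorem \ref{lifting}.} We may assume that $e\in F$ and $\eps<1/2$. Compose the maps given by Proposition \ref{uniform} with the quotient map $\SL_m(\Z)\rightarrow\Gamma_m$, and apply Theorem \ref{stability} to the preimages of $S$ and $F$. For $\cV$-almost every $j$, we get a homomorphism $\pi:\SL_m(\Z)\rightarrow\sU(p\M_2(N_j)p)$ which has trivial relative commutant and satisfies the required estimate. Its image generates an irreducible subfactor of a II$_1$ factor, which must be infinite dimensional.

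By Bekka's theorem \cite{Be07}, an extremal character of $\SL_m(\Z)$, $m\geq 3$, either comes from a finite dimensional representation or vanishes outside the center. So the trace of $\pi(\gamma)$ is zero for non-central $\gamma$. If $m$ is even, then $\pi(-1)=\pm p$. Both $\pi(-1)$ and $p$ are within $\eps$ of $v_{e,j}\oplus 0$, so $\pi(-1)=p$. Thus $\pi$ factors through $\Gamma_m$ and extends to a normal embedding of $L(\Gamma_m)$. Finally, $\|p\|_2$ is within $\eps$ of $1$, which gives the last assertion.
\hfill$\blacksquare$

\medskip
{\bf Proof of Theorem \ref{main}.} Suppose that the ultrapowers are isomorphic. Since $m\geq 4$, Theorem \ref{lifting} embeds $L(\Gamma_m)$ into a corner of $\M_r(L(\Gamma_n))$, for some $r$. As $L(\Gamma_k)$ is a direct summand of $L(\SL_k(\Z))$ for every $k$, this contradicts Proposition \ref{rank}.
\hfill$\blacksquare$

\medskip
{\bf Proof of Corollary \ref{maincor}.} The algebra $L(\Lambda)$ is a II$_1$ factor, because its ultrapower is one. By Theorem \ref{lifting}, $L(\Gamma_m)$ embeds into an amplification of $L(\Lambda)$. Proposition \ref{rank} gives the first assertion. A countable group has the approximation property if and only if its von Neumann algebra has the weak$^*$ operator approximation property \cite{HK94}. The latter passes to amplifications and to von Neumann subalgebras of II$_1$ factors. Since $\Gamma_m$ contains $\SL_3(\Z)$, which fails the approximation property \cite{LS11}, the group $\Lambda$ fails it as well. Hyperbolic groups have this property, since they are weakly amenable \cite{Oz08}.
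\hfill$\blacksquare$

\medskip
We prove Proposition \ref{rank} by sending $m-1$ diagonal directions of $\SL_m(\R)$ to infinity, one after the other. Each of them forces a new ratio of consecutive singular values to become unbounded on the Fourier supports in $\Lambda$, and there are only $n-1$ such ratios.

\subsection{A norm estimate at infinity}
Let $s_1(\lambda)\geq\dots\geq s_n(\lambda)$ be the singular values of $\lambda\in\Lambda$. For $I\subset\{1,\dots,n-1\}$, put
\[\alpha_I(\lambda)=\min_{i\in I}\frac{s_i(\lambda)}{s_{i+1}(\lambda)}\quad\text{and}\quad\beta_I(\lambda)=\max_{i\notin I}\frac{s_i(\lambda)}{s_{i+1}(\lambda)},\]
where an empty minimum is $\infty$ and an empty maximum is $1$. Multiplying $\lambda$ by $\gamma$, on either side, changes each $s_i(\lambda)$ by a factor between $\|\gamma^{-1}\|^{-1}$ and $\|\gamma\|$. Hence it changes $\alpha_I$ and $\beta_I$ by factors bounded in terms of $\gamma$.

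Let $\cP$ be a tracial von Neumann algebra. Put $\cM=\cP\bar\otimes L(\Lambda)$ and $\cA=\cP\otimes_{\min}C_r^*(\Lambda)$. Bounded functions on $\Lambda$ act by multiplication on $L^2(\cM)=L^2(\cP)\otimes\ell^2(\Lambda)$. Consider the $\cM$-bimodule
\[\cH=L^2(\cP)\otimes\ell^2(\Lambda)\otimes\ell^2(\Lambda),\]
the tensor product of the trivial $\cP$-bimodule and the coarse $L(\Lambda)$-bimodule. For $y_1,\dots,y_\ell\in\cM$, we denote by $\|(y_i)\|_{\cH}$ the norm of the operator $\xi\mapsto\sum_iy_i\xi y_i^*$ on $\cH$.

\begin{lemma}\label{tempered}
Let $I\subset\{1,\dots,n-1\}$ and $R\geq 1$.

Then there are $C>0$ and a function $f:\Lambda\rightarrow[0,1]$, equal to $1$ on $\{\beta_I\leq R\}$, with the following property. If $y_1,\dots,y_\ell\in\cA$, and if $\xi_t\in L^2(\cM)$, $t\geq 1$, are vectors of norm at most $1$ supported on $\{\alpha_I>t,\ \beta_I\leq R\}$, then
\[\limsup_{t\rightarrow\infty}\Big|\sum_{i=1}^\ell\langle f\cdot(y_i\xi_t),\xi_ty_i\rangle\Big|\leq C\,\|(y_i)\|_{\cH}.\]
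\end{lemma}

{\it Proof.} Divide $\{1,\dots,n\}$ into blocks by cutting after each $i\in I$. Let $Q<\GL_n(\R)$ be the group of block upper triangular matrices. Let $Q_0<Q$ consist of the matrices with scalar diagonal blocks, and let $Q_1<Q$ consist of those whose diagonal blocks are multiples of orthogonal matrices. Then $Q_0$ is a closed solvable normal subgroup of $Q$, and $Q_1/Q_0$ is compact.

For $\lambda\in\Lambda$, fix a decomposition $\lambda=k_\lambda a_\lambda k_\lambda'$ with $k_\lambda,k'_\lambda$ orthogonal and $a_\lambda=\diag(s_1(\lambda),\dots,s_n(\lambda))$. Let $d_\lambda$ be obtained by dividing each block of $a_\lambda$ by its first entry. If $\beta_I(\lambda)$ stays bounded, then $d_\lambda$ stays in a compact subset of $Q$.

\medskip
{\bf Claim.} Fix $\gamma\in\Lambda$. For $\beta_I(\lambda)\leq R$, the matrices $(k_{\gamma\lambda}d_{\gamma\lambda})^{-1}\gamma k_\lambda d_\lambda$ and $k_{\lambda\gamma}^{-1}k_\lambda$ lie in a compact subset of $\GL_n(\R)$. Their limit points as $\alpha_I(\lambda)\rightarrow\infty$ belong to $Q_1$.

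\medskip
The first assertion is clear. For the second, let $\lambda'$ be $\gamma\lambda$ or $\lambda\gamma$. Put $T=k_{\lambda'}^{-1}\gamma k_\lambda$ in the first case and $T=k_{\lambda'}^{-1}k_\lambda$ in the second. Then $Ta_\lambda=a_{\lambda'}T'$, where $T$ and $T'$ stay in a compact subset of $\GL_n(\R)$. Moreover, $T'$ is orthogonal in the first case, and $T$ is orthogonal in the second. Since $T_{ij}s_j(\lambda)=s_i(\lambda')T'_{ij}$, the limit points of $T$ are block upper triangular and those of $T'$ are block lower triangular. An orthogonal block triangular matrix is block diagonal, which settles the second case. In the first case, the diagonal blocks of $d_{\lambda'}^{-1}Td_\lambda$ are bounded multiples of those of $T'$, and the latter are orthogonal in the limit. This proves the claim.

Choose a non-negative, compactly supported, $Q_1$-invariant unit vector $\omega\in L^2(Q/Q_0)$. Choose a compact $Q_1$-invariant set $E\subset Q/Q_0$ which contains the support of $d_\lambda\omega$ whenever $\beta_I(\lambda)\leq R$. Put
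\[\omega'=\|\omega\|_1^{-1}1_E,\qquad C=\|\omega'\|_2,\qquad f(\lambda)=\langle d_\lambda\omega,\omega'\rangle.\]
Then $0\leq f\leq 1$, and $f=1$ on $\{\beta_I\leq R\}$.

By norm approximation, we may assume that the $y_i$ are supported on a finite set $F\subset\Lambda$. Let $\eta>0$. Let $\Omega\subset Q$ be a compact set which contains, for all $\gamma\in F$, the limit points from the claim and the matrices $d_{\gamma\lambda}$ with $\beta_I(\lambda)\leq R$. Let $\varrho$ be an infinite multiple of the regular representation of $\GL_n(\R)$, on a Hilbert space $\cL$. Since $Q_0$ is amenable, the representation of $Q$ on $L^2(Q/Q_0)$ is weakly contained in $\varrho|_Q$. So there are $\psi,\psi'\in\cL$, of norms $1$ and $C$, which are moved by less than $\eta$ by $\Omega\cap Q_1$ and satisfy
\[|\langle\varrho(q)\psi,\psi'\rangle-\langle q\omega,\omega'\rangle|<\eta,\quad\text{for all }q\in\Omega.\]

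Define operators $V,V':L^2(\cM)\rightarrow L^2(\cM)\otimes\cL$, of norms $1$ and $C$, by
\[V(\xi\otimes\delta_\lambda)=\xi\otimes\delta_\lambda\otimes\varrho(k_\lambda d_\lambda)\psi,\qquad V'(\xi\otimes\delta_\lambda)=\xi\otimes\delta_\lambda\otimes\varrho(k_\lambda)\psi'.\]
On $L^2(\cM)\otimes\cL$, let $u_\gamma$ act on the left as $u_\gamma\otimes\varrho(\gamma)$. Let the left action of $\cP$ and the right action of $\cM$ be those on $L^2(\cM)$. Since $\Lambda$ is discrete, $\varrho|_\Lambda$ is a multiple of the regular representation, so this bimodule is a multiple of $\cH$. By the claim and the continuity of $\varrho$, for large $t$ the three vectors
\[y_i(V\xi_t)-V(y_i\xi_t),\qquad(V'\xi_t)y_i-V'(\xi_ty_i),\qquad(V'^*V-f)(y_i\xi_t)\]
have norm $O(\eta)$, with a constant depending only on the $y_i$. Hence, for large $t$,
\[\sum_i\langle f\cdot(y_i\xi_t),\xi_ty_i\rangle=\Big\langle\sum_iy_i(V\xi_t)y_i^*,V'\xi_t\Big\rangle+O(\eta).\]
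The inner product on the right has modulus at most $C\|(y_i)\|_{\cH}$, and $\eta$ is arbitrary.
\hfill$\blacksquare$

\subsection{The inductive step}
Assume the setting of Proposition \ref{rank} and keep the notation of Section \ref{sectioncocycle}. Let $\cP_0=L^\infty(X)\rtimes G$ be the crossed product by $G$ {\it as a discrete group}, with canonical unitaries $z_g$. We apply the previous subsection with $\cP=\cP_0\otimes\M_r(\C)$, so that $\cM=\cP_0\bar\otimes\M_r(L(\Lambda))$. Define
\[w(g)=\sum_{\gamma\in\Gamma}z_g1_{\{x\,|\,c(g,x)=\gamma\}}\otimes\pi(u_\gamma)\in\cM,\quad\text{for }g\in G.\]
These are non-zero partial isometries, with $w(g)w(h)=w(gh)$ and $w(g)^*=w(g^{-1})$. For a finite set $F\subset\Gamma$, let $w_F(g)$ be the partial sum over $\gamma\in F$.

For $1\leq k\leq m$, let $G_k<G$ be the copy of $\SL_k(\R)$ in the upper left corner, and let $Z_k$ be its centralizer in $G$. We view $\SO(k)$ as a subgroup of $G_k$.

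\begin{lemma}\label{pingpong}
Let $2\leq k\leq m$, $\ell\geq k$ and $\eps>0$.

Then there are $b\in G_k\cap Z_{k-1}$, $o_1,\dots,o_\ell\in\SO(k)$, and contractions $y_1,\dots,y_\ell\in\cA$ such that $\|y_i-w(o_ibo_i^{-1})\|_2\leq\eps$ for all $i$, and $\|(y_i)\|_{\cH}\leq 2\sqrt{m\ell}$.
\end{lemma}

{\it Proof.} Let $e_k$ be the last basis vector of $\R^k$, and choose the $o_i$ so that any $k$ of the vectors $o_ie_k$ are linearly independent. In the projective space of $\R^k$, choose disjoint open neighborhoods $E_i^+$ of the points $\R o_ie_k$. Choose also open neighborhoods $E_i^-$ of the hyperplanes $(o_ie_k)^\perp$, so small that no point lies in $k$ of them. If $b=\diag(t^{-1},\dots,t^{-1},t^{k-1})\in G_k$ with $t$ large, then $g_i=o_ibo_i^{-1}$ maps the complement of $E_i^-$ into $E_i^+$. The first $k$ entries of the first column give an almost everywhere defined $G_k$-equivariant map from $G$ to the projective space. Taking preimages, we regard the $E_i^\pm$ as subsets of $G$.

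Choose $F$ so that $\|w_F(g_i)-w(g_i)\|_2\leq\eps/2$ for all $i$. Let $T_i$ be the contraction $\xi\mapsto w_F(g_i)\xi w_F(g_i)^*$ on $\cH$. We have $\cH=L^2(\cP_0)\otimes\cK\otimes\overline{\cK}$, where $\cK=\C^r\otimes\ell^2(\Lambda)$. Since $\mathrm{id}\otimes\pi\otimes\bar\pi$ is contractive on the minimal tensor product, in order to bound $\|\sum_iT_i\|$ we may replace $(\pi,\cK)$ by the regular representation on $\ell^2(\Gamma)$.

Identify $L^\infty(G)$ with $L^\infty(X)\bar\otimes\ell^\infty(\Gamma)$ through $(x,\gamma)\mapsto\hat x\gamma$, and let it act by left multiplication on the first two tensor factors. The definition of $c$ gives $T_i1_E=1_{g_iE}T_i$, for every Borel set $E\subset G$. Therefore $T_i=T_i1_{E_i^-}+1_{E_i^+}T_i(1-1_{E_i^-})$, and the Cauchy--Schwarz inequality yields
\[\Big\|\sum_iT_i\Big\|\leq\sqrt\ell\,\Big\|\sum_i1_{E_i^-}\Big\|^{1/2}+\sqrt\ell\,\Big\|\sum_i1_{E_i^+}\Big\|^{1/2}\leq 2\sqrt{m\ell}.\]

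It remains to move the elements $w_F(g_i)$ into $\cA$. They lie in $\cP\otimes\mathcal O$, for a finite dimensional operator system $\mathcal O\subset L(\Lambda)$. Discrete subgroups of $\GL_n(\R)$ are exact, and exact C$^*$-algebras are locally reflexive \cite[Chapters 5 and 9]{BO08}. As in \cite{Oz04}, this provides contractive completely positive maps $\Psi:\mathcal O\rightarrow C_r^*(\Lambda)$ which converge to the identity pointwise ultraweakly. After taking convex combinations, they converge pointwise in $\|\cdot\|_2$. For a suitable $\Psi$, the contractions $y_i=(\mathrm{id}\otimes\Psi)(w_F(g_i))$ are within $\eps$ of $w(g_i)$. Finally,
\[\|(y_i)\|_{\cH}=\Big\|(\mathrm{id}\otimes\Psi\otimes\bar\Psi)\Big(\sum_iT_i\Big)\Big\|\leq 2\sqrt{m\ell},\]
as desired.
\hfill$\blacksquare$

\begin{definition}
A set $I\subset\{1,\dots,n-1\}$ is {\it $k$-attainable} if
\[\inf_{R\geq 1}\ \sup_{a\in Z_k}\|1_{\{\alpha_I>R\}}\cdot w(a)\|_2>0.\]
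\end{definition}

The empty set is $m$-attainable. Applying the next lemma $m-1$ times produces a subset of $\{1,\dots,n-1\}$ with at least $m-1$ elements, and so proves Proposition \ref{rank}.

\begin{lemma}
Let $2\leq k\leq m$ and let $I$ be $k$-attainable.

Then there is $j\in\{1,\dots,n-1\}\setminus I$ such that $I\cup\{j\}$ is $(k-1)$-attainable.
\end{lemma}

{\it Proof.} Assume the contrary. Fix $\delta>0$ smaller than the infimum in the definition of $k$-attainability of $I$, and put $\eps=\delta^2/14$. Let $P_R$ be the operator of multiplication by the indicator function of
\[\{\alpha_I>R,\ \beta_I>R\}=\bigcup_{j\notin I}\{\alpha_{I\cup\{j\}}>R\}.\]
By our assumption, there is $R_0\geq 1$ with $\|P_{R_0}w(a)\|_2\leq\eps/3$, for all $a\in Z_{k-1}$.

We first extend this estimate to conjugates by $\SO(k)$. By Lemma \ref{cocycle}(2), $w_F(o)$ tends to $w(o)$ in $\|\cdot\|_2$ as $F$ increases, uniformly in $o\in\SO(k)$. In $w_F(o)$, replace each $\pi(u_\gamma)$ by a nearby finitely supported contraction, given by Kaplansky's theorem. The result is a contraction, since the sets $\{x\,|\,c(o,x)=\gamma\}$ are disjoint. Thus each $w(o)$ is within $\eps/3$ of a contraction $y_o$ supported on a finite subset of $\Lambda$ which does not depend on $o$. If $R$ is large enough, then $P_R(y_o\xi y_o^*)=0$ whenever $P_{R_0}\xi=0$. For such an $R$,
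\begin{equation}\label{tight}
\|P_Rw(oao^{-1})\|_2\leq\eps,\quad\text{for all }o\in\SO(k)\text{ and }a\in Z_{k-1}.
\end{equation}
Let $C$ and $f$ be given by Lemma \ref{tempered} for $I$ and $R$. Let $\ell\geq k$ be arbitrary, take $b,o_i,y_i$ from Lemma \ref{pingpong}, and put $g_i=o_ibo_i^{-1}\in G_k$.

Let $\chi:[0,\infty]\rightarrow[0,1]$ be equal to $0$ on $[0,1]$, affine on $[1,2]$, and equal to $1$ on $[2,\infty]$. Put $h_t=\chi(t^{-1}\log\alpha_I)$. As $t\rightarrow\infty$, the function $h_t$ becomes uniformly close to any fixed left or right translate of itself. So it commutes asymptotically, in operator norm, with the left and right actions of every element of $\cA$ on $L^2(\cM)$. By the choice of $\delta$, there are $a_t\in Z_k$ such that $\zeta_t=h_t\cdot w(a_t)$ has norm at least $\delta$. Define
\[\xi_t=1_{\{\beta_I\leq R\}}\cdot\zeta_t\qquad\text{and}\qquad\eta_{i,t}=h_t\cdot w(g_ia_t)=h_t\cdot w(a_tg_i).\]

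Since $\|y_i-w(g_i)\|_2\leq\eps$, the three vectors $y_i\zeta_t-\eta_{i,t}$, $\zeta_ty_i-\eta_{i,t}$ and $y_i^*\eta_{i,t}-\zeta_t$ have norm at most $\eps+o(1)$. In particular, $\|\eta_{i,t}\|_2^2\geq\delta^2-2\eps-o(1)$.

Next, $g_ia_t=o_i(ba_t)o_i^{-1}$, and both $a_t$ and $ba_t$ belong to $Z_{k-1}$. So for large $t$, \eqref{tight} gives $\|\xi_t-\zeta_t\|_2\leq\eps$ and $\|f\cdot\eta_{i,t}-\eta_{i,t}\|_2\leq\eps$. Altogether,
\[\|f\cdot(y_i\xi_t)-\eta_{i,t}\|_2\leq 3\eps+o(1)\quad\text{and}\quad\|\xi_ty_i-\eta_{i,t}\|_2\leq 2\eps+o(1).\]
All of these vectors have norm at most $1$, and hence
\[\liminf_{t\rightarrow\infty}\ \mathrm{Re}\,\langle f\cdot(y_i\xi_t),\xi_ty_i\rangle\geq\delta^2-7\eps=\delta^2/2,\quad\text{for every }i.\]
Lemma \ref{tempered} now implies that $\ell\delta^2/2\leq 2C\sqrt{m\ell}$. Since $C$ and $\delta$ do not depend on $\ell$, this is false for large $\ell$.
\hfill$\blacksquare$

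\end{document}
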